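\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rema}[prop]{Remarks}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf R}
\newcommand{\LL}{\mathcal L}
\newcommand{\GG}{\mathcal G}
\newcommand{\EE}{\mathcal E}
\newcommand{\PP}{\mathcal P}
\newcommand{\Sy}{\mathcal A}
\newcommand{\ep}{\varepsilon}
\newcommand{\dr}{\mathfrak d}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

\begin{document}
\title{On approximate solutions of cross-diffusion equations. Finite-time blow-up for the Shigesada--Kawasaki--Teramoto system.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that classical solutions of the multi-species Shigesada--Kawasaki--Teramoto (SKT) system can blow up in finite time. The number of species is fixed, the space dimension $d$ is any sufficiently large integer, all coefficients are positive, and the cross-diffusion is $O(d^{-1/2})$. On any smooth bounded domain, with no-flux boundary conditions, some smooth positive data produce a solution which stays bounded and positive but becomes discontinuous at a prescribed point. The method is to pass from an approximate to an exact solution by means of a control inequality. In the first half of the paper we study the limit $d\to\infty$ in similarity variables, and solve explicitly a bilinear model arising there. In the second half this explicit solution is turned into a discretely self-similar SKT solution, which is then transplanted to bounded domains.
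\end{abstract}

\noindent\textbf{Keywords:} Cross-diffusion, SKT system, blow-up, approximate solutions.\\
\textbf{AMS Subject classifications:} 35K59, 35B44, 35K51, 92D25.

\tableofcontents

\section{Introduction.}
The SKT system \cite{SKT} describes $N$ populations whose mobilities grow with crowding. Without reaction terms, it reads
\begin{equation}\label{skt}
\partial_tu=\Delta F(u),\qquad F_i(u):=u_i\Big(a_{i0}+\sum_{j=1}^Na_{ij}u_j\Big)\quad(i=1,\dots,N),
\end{equation}
with $a_{i0}>0$, $a_{ij}\ge0$. It is usually posed on a smooth bounded domain $\Omega\subset\R^d$, with $\partial_\nu u=0$ on $\partial\Omega$. By the theory of Amann \cite{Am}, each smooth positive datum has a unique maximal classical solution, which is global if its $W^{1,q}$ norm stays bounded for some $q>d$. Whether classical solutions are always global is a long-standing open question. Here we show that they are not.

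The literature on \eqref{skt} is very large. Global weak solutions exist under detailed balance, or when self-diffusion dominates \cite{CDJ}. Global smooth solutions are known for two species if the cross-diffusion is small in terms of the data \cite{Deu}. They are also known for two species with triangular coefficients, in any dimension with self-diffusion \cite{HNP} and in three dimensions without it \cite{BDD}. For triangular systems with any number of species, a singularity requires the $L^\infty$ norm to diverge \cite{Ber}.

On the negative side, the closest results known to us concern other equations. Star\'a and John \cite{SJ} and Mooney \cite{Mo} constructed quasilinear parabolic systems whose solutions lose continuity, and Pierre and Schmitt \cite{PS} found blow-up in reaction-diffusion systems with control of mass. From these works we borrow the idea of choosing a self-similar singularity first, and fitting the equation to it. The present situation differs in the following respects.

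(i) In those examples whole functions can be adjusted. In \eqref{skt} there are only finitely many constants, and all of them must be nonnegative.

(ii) Our solutions are bounded and bounded away from zero. So, $L^\infty$ bounds do not imply regularity for \eqref{skt}, in contrast with the triangular case.

(iii) The singular profile is not explicit. We obtain it by the method of Morosi and Pizzocchero \cite{MP}. One estimates the error of an approximate solution and the growth of the nonlinearity around it; an inequality between these estimators then gives an exact solution nearby. In \cite{MP} this is used to prove regularity for the Navier--Stokes equations, while here it produces a singularity.

\head{First half: the limit of large dimension.} Section \ref{s2} contains the control inequality and the main result. In Section \ref{s3} we pass to similarity variables centered on the collapsing sphere $|x|^2=2d(T-t)$. Near this sphere, a cross-diffusion of size $d^{-1/2}$ acts as a first order flux of size one. In Section \ref{s4} we solve explicitly a bilinear system of this type, with coefficients of both signs. In Section \ref{s5} we enlarge it so that its linearization has a right inverse, uniformly in $d$.

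\head{Second half: application to the SKT system.} In Section \ref{s6} each product in the model is realized by a pair of species. The negative coefficients are removed by one faster species, which approximately cancels a weighted sum of all the others. The fast species brings one scalar solvability condition, which is met by the intermediate value theorem. Section \ref{s7} treats bounded domains. Technical proofs are in Appendices \ref{apA}--\ref{apC}.

Besides elementary functional analysis, we use the Schauder estimates for linear systems $\partial_t-\mathsf A\Delta$ and $\partial_t-\operatorname{div}\mathsf A\nabla$, where the matrix $\mathsf A$ is H\"older continuous with uniformly positive definite symmetric part. We need the interior estimates, solvability of the Neumann problem in $C^{2+\mu,1+\mu/2}$, and the resulting higher regularity; see \cite[Ch.~VII]{LSU}, \cite{Sch}.

\section{The control inequality. The main result.}\label{s2}
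In \cite{MP} the linear part of the problem is inverted by a semigroup. We are free to choose the datum and the coefficients, so we use a right inverse instead.

\begin{prop}\label{control}
Let $\mathcal X,\mathcal Y$ be Banach spaces, and let $\GG$ be a $C^1$ map from the closed unit ball around $U_{ap}\in\mathcal X$ to $\mathcal Y$. Let $L:\mathcal X\to\mathcal Y$ be bounded and linear, with a linear right inverse $S$ of norm at most $\Gamma$. Suppose that
\[
\|\GG(U_{ap})\|\le\EE,\qquad\|\GG'(U)-L\|\le\ell(\|U-U_{ap}\|),
\]
with $\EE>0$ and $\ell$ nondecreasing. If $r\in(0,1]$ fulfills the control inequality
\begin{equation}\label{ci}
\Gamma\big(\EE+r\,\ell(r)\big)\le r,
\end{equation}
then $\GG$ has a zero within distance $r$ of $U_{ap}$. If $\GG$ depends continuously on a parameter, the other objects being fixed, so does this zero.
\end{prop}
\begin{proof}
On the ball $\|g\|\le r/\Gamma$, the map $g\mapsto g-\GG(U_{ap}+Sg)$ has Lipschitz constant at most $\Gamma\ell(r)<1$. By \eqref{ci} it sends this ball into itself. Apply the contraction principle.
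\end{proof}
If $\ell(r)=\EE+cr$ and $\EE$ is small in terms of $c$ and $\Gamma$, then $r=2\Gamma\EE$ solves \eqref{ci}.

\begin{prop}[Main result]\label{main}
There are $N$, $d_0$ and $c_*$ such that, for each $d\ge d_0$, one can find coefficients
\[
a_{i0}>0,\qquad|a_{i0}-1|\le c_*d^{-1/2},\qquad0<a_{ij}\le c_*d^{-1/2}\qquad(1\le i,j\le N)
\]
for which (i) and (ii) hold.

(i) Eq.~\eqref{skt} has a nonconstant, smooth, radial solution $\Phi$ on $\R^d\times(-\infty,0)$ with
\[
|\Phi_i-1|\le1/4,\qquad\Phi(e^{-\pi}x,e^{-2\pi}t)=\Phi(x,t).
\]
It extends smoothly to $t=0$, $x\ne0$.

(ii) Let $\Omega\subset\R^d$ be a smooth bounded domain and $x_0\in\Omega$. There are $T,\mu>0$ and a solution $u\in C^\infty(\overline\Omega\times[0,T))$ of \eqref{skt}, with $\partial_\nu u=0$ and $1/4\le u_i\le7/4$, such that
\begin{equation}\label{asy}
u(x,t)=\Phi(x-x_0,t-T)+O\big((|x-x_0|^2+T-t)^{\mu/2}\big).
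\end{equation}
It has no continuous extension to $(x_0,T)$. Every H\"older norm of $u(t)$ is unbounded as $t\to T$, and
\[
\limsup_{t\to T}\,(T-t)^{1/2}\|\nabla u(t)\|_\infty>0.
\]
\end{prop}

\begin{rema}
(i) The same proof applies on a flat torus.

(ii) We do not compute $N$ or $d_0$, and we make no claim about two species, low dimensions, or coefficients in detailed balance. The data are specially chosen, and no stability of the blow-up is asserted.
\end{rema}

\section{Similarity variables. Linear estimates.}\label{s3}
\head{The equation.} For $t<0$, put
\[
\ep:=\sqrt{2/d},\qquad\tau:=-\log|t|,\qquad\rho:=\frac{|x|^2}{2d|t|}=:1+\ep\zeta .
\]
Thus $\zeta$ ranges over $I:=(-1/\ep,\infty)$. On radial functions, one has $|t|(\partial_t-\Delta)=\LL$ and $\ep|t|\Delta=D$, where
\[
\LL:=\partial_\tau+\zeta\partial_\zeta-\rho\,\partial_\zeta^2,\qquad D:=\partial_\zeta+\ep\rho\,\partial_\zeta^2 .
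\]
Hence the equation $\partial_tu=\Delta(u(1+\ep q))$ becomes
\begin{equation}\label{sim}
\LL u=D(uq).
\end{equation}
We seek solutions of period $2\pi$ in $\tau$. We allow any $\ep\in[0,1/10]$, with $I=\R$ and $\rho=1$ when $\ep=0$. A prime denotes $\partial_\zeta$.

\head{Function spaces.} For $f=\sum_{k\in\mathbf Z}f_k(\zeta)e^{ik\tau}$, with Lebesgue norms taken on $I$, we set
\begin{gather*}
\|f_k\|_H:=\|f_k\|_\infty+\|f_k'\|_2+\|\rho f_k''\|_2,\\
\|f\|_X:=\sum_k(1+|k|)\|f_k\|_H,\qquad\|f\|_Y:=\sum_k(1+|k|)\|f_k\|_2,\\
\|f\|_{X_+}:=\|f\|_X+\|\LL f\|_Y .
\end{gather*}
These norms define Banach spaces $X,Y,X_+$, and $D:X\to Y$ has norm at most one. We will often use the identities
\begin{equation}\label{id}
\zeta f_k'=(\LL f)_k+\rho f_k''-ikf_k,\qquad\LL(fg)=f\LL g+g\LL f-2\rho f'g'.
\end{equation}
We denote by $\Sy$ the set of trigonometric polynomials in $\tau$ whose coefficients are smooth on $\R$ and obey $|\partial_\zeta^jf_k|\le C_j(1+|\zeta|)^{-j}$ for all $j\ge0$. With $\gamma$ the standard Gaussian density, we put
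\[
\langle f\rangle_\beta:=\int_\R f_0(\zeta)\gamma(\zeta-\beta)\,d\zeta\qquad(\beta\in\R).
\]

\begin{lemma}\label{alg}
Multiplication is bounded on $X$ and on $X_+$, uniformly in $\ep$.
\end{lemma}

\begin{lemma}\label{lin}
Let $\beta\in\mathbf C$, $|\im\beta|\le1$, $\ep(1+|\beta|)\le1/10$, and put $\LL_\beta:=\LL-\beta D$. There are a linear map $R_\beta:Y\to X$, a linear form $\delta_\beta$ on $Y$ and a function $\chi_\beta\in Y$, all bounded by an absolute constant, with these properties.

(i) $\LL_\beta R_\beta g=g-\delta_\beta(g)\chi_\beta$ and $(R_\beta g)_0(\re\beta)=0$. Moreover, $\delta_\beta(\chi_\beta)=1$ and $R_\beta\chi_\beta=0$.

(ii) If $f\in X$ and $\LL_\beta f\in Y$, then $\delta_\beta(\LL_\beta f)=0$ and $R_\beta\LL_\beta f=f-f_0(\re\beta)$.

(iii) If $\ep=0$ and $\beta$ is real, then $\delta_\beta(g)=\langle g\rangle_\beta$.

(iv) If $\ep=0$, $f\in\Sy$ and $\langle f'\rangle_0=0$, then $R_0Df\in\Sy$.
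\end{lemma}
In particular, for fixed $\beta$ the map $R_\beta:Y\to X_+$ is bounded uniformly in $\ep$.

\head{The limit $\boldsymbol{\ep\to0}$.} Let $\ep$ run through a sequence tending to zero; the constant sequence $0$ is allowed. Elements of $Y$ are extended by zero outside $I$. We say that $f^\ep\to f$ \emph{locally} if $f^\ep$ is bounded in $X_+$ and each Fourier coefficient converges locally uniformly.

\begin{lemma}\label{lim}
(i) A bounded sequence in $X_+$ has a locally convergent subsequence. Local convergence implies locally uniform convergence in $(\zeta,\tau)$, and the norms in $X$ and $X_+$ are lower semicontinuous under it.

(ii) Fix $\beta$ and let $g^\ep\to g$ in $Y$. Then $R_\beta g^\ep\to R_\beta g$ locally, $DR_\beta g^\ep\to DR_\beta g$ in $Y$, and $\delta_\beta(g^\ep)\to\delta_\beta(g)$. Also $\chi_\beta$ converges in $Y$.

(iii) If $V\in\Sy$, $V=O(1/|\zeta|)$ and $f^\ep\to f$ locally, then $D(Vf^\ep)\to(Vf)'$ in $Y$.
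\end{lemma}
These three lemmas are proved in Appendix \ref{apA}.

\section{A bilinear model and its explicit solution.}\label{s4}
Throughout this section $\ep=0$. We call $\dr(f):=\langle f'\rangle_0$ the \emph{drift} of $f\in\Sy$. If the drift vanishes we put $Kf:=R_0Df$, so that $Kf\in\Sy$ and $\LL Kf=Df$.

\head{Monomials.} Let $z:=\zeta+i$. For $k\in\mathbf Z$ and $j\ge0$, put
\[
m_{k,j}:=e^{-ik\tau}z^{ik-j}\in\Sy,
\]
and let $\PP_k$ be the complex span of $m_{k,0},m_{k,1},\dots$. For $k\neq0$ we define a linear map $\Lambda:\PP_k\to\PP_k$ by
\begin{equation}\label{Lam}
\Lambda m_{k,j}:=-g_k(j)\,m_{k,j-1}-i\,m_{k,j}-(ik-j)\,m_{k,j+1},\qquad g_k(j):=\frac j{ik+1-j}.
\end{equation}
Differentiation gives $\LL f=D\Lambda f$. So, by Lemma \ref{lin} (ii), $K\Lambda f=f$ for $f\in\PP_k$.

For $k_1,k_2\ne0$ we consider the products
\[
P_{j_1j_2}:=m_{k_1,j_1}\Lambda m_{k_2,j_2}+m_{k_2,j_2}\Lambda m_{k_1,j_1}.
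\]
By polarization, $\re P_{j_1j_2}$ and $\im P_{j_1j_2}$ are real linear combinations of functions $A\cdot KA$. Here each $A$ is a real combination of the real and imaginary parts of $\Lambda m_{k_1,j_1}$ and $\Lambda m_{k_2,j_2}$.

\begin{lemma}\label{prod}
Let $k=k_1+k_2$.

(i) If $p\ge8$ and $p\le j\le p+3$, then $m_{k,j}$ is a linear combination of the $P_{j_1j_2}$ with $2\le j_1,j_2\le p-1$.

(ii) If $k_1\ne k_2$, each $m_{k,j}$ is a linear combination of the $P_{j_1j_2}$.
\end{lemma}
\begin{proof}
For $j_1+j_2=j+1$, Eq.~\eqref{Lam} gives
\[
P_{j_1j_2}=-\big(g_{k_1}(j_1)+g_{k_2}(j_2)\big)m_{k,j}-2i\,m_{k,j+1}-(ik-j-1)\,m_{k,j+2}.
\]
So it suffices to find two splittings of $j+1$ with different first coefficients.

(i) As a function of $j_1$, this coefficient is rational, with the two distinct simple poles $1+ik_1$ and $j-ik_2$. It therefore takes each value at most twice. The number of admissible splittings is $2p-2-j\ge3$.

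(ii) Use $(j+1,0)$ and $(0,j+1)$.
\end{proof}

\head{The core.} This is the family of the real and imaginary parts of
\[
m_{k,j},\qquad k\in\{\pm1,\pm2\},\quad0\le j\le8 .
\]
Each such $k$ is a sum of two elements of $\{\pm1,\pm2\}$. The only term of \eqref{Lam} that leaves the span of the core is a multiple of $m_{k,9}=K\Lambda m_{k,9}$. Lemma \ref{prod} (i), with $p=8$, applies to $\Lambda m_{k,9}$. Thus the members $s_j$ of the core fulfill
\begin{equation}\label{core}
\LL s_j=D\Big(\sum_lB^c_{jl}s_l+KP_j\Big),
\end{equation}
where $P_j$ has zero drift and is a real combination of products $A\cdot KA$. Two features will be needed.

(C1) In these products $A$ lies in the span of the core, and both $A$ and $KA$ are $O(1/|\zeta|)$.

(C2) The matrix $B^c$ is diagonalizable, and its eigenvalues have imaginary parts $\pm1$.

To check (C2), note that $B^c$ is the real form of four tridiagonal matrices with diagonal $-i$. In each of them the products of opposite off-diagonal entries are $(ik-j)g_k(j+1)=j+1>0$. Such a matrix is similar to a real symmetric one minus $i$ times the identity.

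\begin{defi}
A \emph{list} is a finite sequence of real functions $s_1,\dots,s_n\in\Sy$ beginning with the core, in which each further member has the form
\[
s_j=K(f+KP_j).
\]
Here $f$ lies in the span of the earlier members. The function $P_j$ is a real combination of products $A\cdot KA$, with $A$ in that span and $A_0=0$. The drifts of $P_j$ and of $f+KP_j$ must vanish. A function is \emph{attainable} if it lies in the span of some list.
\end{defi}
Lists can be concatenated, so the attainable functions form a real vector space.

\begin{lemma}\label{dense}
The derivatives of attainable functions are dense in the space of real elements of $Y$.
\end{lemma}
\begin{proof}
\emph{Step 1. $\re\PP_k$ is attainable for $k\ne0$.} Suppose this is known for $|k|\le2$ up to the index $j=p\ge8$. By \eqref{Lam}, $\Lambda m_{k,p+1}$ is a multiple of $m_{k,p}$ plus $KP$, with $P$ in the span of $m_{k,p},\dots,m_{k,p+3}$. So Lemma \ref{prod} (i) gives the index $p+1$, and induction settles $|k|\le2$.

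For $|k|\ge3$, argue by induction on $|k|$. Write $f\in\PP_k$ as $KK\Lambda^2f$, and apply Lemma \ref{prod} (ii) to $\Lambda^2f$ with $k_2=\pm1$.

\emph{Step 2. For each $k$, the functions $(\zeta\pm i)^{ik-2-l}$, $l\ge0$, span a dense subspace of $L^2(\R)$.} Let $\varphi\in L^2$ annihilate them. Then the holomorphic function $w\mapsto\int\varphi(\zeta)(\zeta+w)^{ik-2}d\zeta$ vanishes on both half-planes. For $\pm\im w>0$, the kernel is a nonzero multiple of $\int_0^\infty t^{1-ik}e^{\pm it(\zeta+w)}dt$. Hence the Fourier transform of $\varphi$ vanishes.

Applied to the derivatives of $\PP_k$ and of $\overline{\PP_{-k}}$, this proves the density in every nonzero harmonic.

\emph{Step 3. The zero harmonic.} Let $P\in\re\PP_0$, with $P'$ orthogonal to $\gamma$ and $\zeta\gamma$. The function $v=(KP)'$ solves $\zeta v-v'=P'$, whence $\dr(KP)=\int\zeta\gamma P'=0$. So $KKP$ is attainable, by Lemma \ref{prod} (ii) with $k_1=-k_2=1$.

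By Step 2, such $P'$ are dense in $\{\gamma,\zeta\gamma\}^\perp$. On this space the map $g\mapsto(R_0(R_0g)')'$, which sends $P'$ to $(KKP)'$, is bounded in $L^2$. Its range contains each $v\in C_c^\infty$: take $g=(\zeta-\partial_\zeta)^2v$.
\end{proof}

\head{The model.} By Lemma \ref{dense}, we can fix a list having a member $\bar h=\bar s_\iota$ with $\dr(\bar h)\ne0$. From now on, explicit objects carry a bar. We consider any list $\bar s_1,\dots,\bar s_n$ extending this one.

Enumerate as $\bar A_r$, $r\ge3$, the functions $A$ occurring in its products. We add two more, which occur in no $P_j$ and will be used only in Lemma \ref{sign}:
\begin{equation}\label{extra}
\bar A_1:=\re\Lambda(m_{1,0}-m_{1,2}),\qquad\bar A_2:=\re\Lambda(m_{1,0}+m_{1,2}).
\end{equation}
Both are expressed through the core. For all $r$, put
\[
\bar b_r:=K\bar A_r,\qquad\bar\lambda_r:=-\dr(\bar A_r\bar b_r)/\dr(\bar h),\qquad\bar y_r:=K(\bar A_r\bar b_r+\bar\lambda_r\bar h).
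\]
Write $P_j=\sum_rC_{jr}\bar A_r\bar b_r$. Since $\dr(P_j)=0$, we have
\begin{equation}\label{Cl}
\sum_rC_{jr}\bar\lambda_r=0,\qquad\sum_rC_{jr}\bar y_r=KP_j .
\end{equation}
We have thus found a solution $\bar U$, at $\ep=0$, of the system
\begin{equation}\label{model}
\begin{aligned}
\LL s_j&=D\ell_j,&\ell_j&:=\textstyle\sum_lB_{jl}s_l+\sum_rC_{jr}y_r,\\
\LL b_r&=DA_r,&A_r&:=\textstyle\sum_j\alpha_{rj}s_j,\\
\LL y_r&=D(A_rb_r+\lambda_rh),\quad&h&:=s_\iota .
\end{aligned}
\end{equation}
The unknown $U$ consists of the real functions $s_j,b_r,y_r\in X_+$ \emph{and} the real numbers $B_{jl},\alpha_{rj},\lambda_r$. The matrix $C$ is fixed.

\section{The linearized model in large dimension.}\label{s5}
Let $\GG_\ep(U)$ be the vector of the differences between the two sides of \eqref{model}, with components in $Y$. This is a polynomial map with bounds uniform in $\ep$. For $f\in\Sy$, both $\ep\zeta f''$ and $\ep\rho f''$ are $O(\ep)$ in $Y$. Therefore
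\begin{equation}\label{err}
\|\GG_\ep(\bar U)\|=O(\ep).
\end{equation}

\begin{prop}\label{right}
The list can be chosen so that, for all small $\ep\ge0$, the derivative $\GG_\ep'(\bar U)$ has a linear right inverse bounded uniformly in $\ep$.
\end{prop}
\begin{proof}
Variations are marked by a dot, and the right hand sides are called $g^s,g^b,g^y$. Since $\delta_0(D\bar h)\to\dr(\bar h)\ne0$, the operator
\begin{equation}\label{Rhat}
\hat Rg:=R_0\Big(g-\frac{\delta_0(g)}{\delta_0(D\bar h)}D\bar h\Big)
\end{equation}
is uniformly bounded from $Y$ to $X_+$. It inverts $\LL$ up to a multiple of $D\bar h$. In each equation of \eqref{model} such a multiple is absorbed by varying $B_{j\iota}$, $\alpha_{r\iota}$ or $\lambda_r$.

\emph{Step 1. Reduction to the core.} Given $\dot s$, we solve the equations for $\dot b_r$ and $\dot y_r$ by
\begin{gather*}
\dot b_r=\hat R\Big(D\sum_j\bar\alpha_{rj}\dot s_j+g_r^b\Big),\qquad\dot A_r=\sum_j\bar\alpha_{rj}\dot s_j+\dot\alpha_{r\iota}\bar h,\\
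\dot y_r=\hat y_r+\bar\lambda_r\hat RD\dot h,\qquad\hat y_r:=\hat R\big(D(\dot A_r\bar b_r+\bar A_r\dot b_r)+g_r^y\big),
\end{gather*}
with the corresponding values of $\dot\alpha_{r\iota}$ and $\dot\lambda_r$. By \eqref{Cl}, $C\dot y=C\hat y$.

Hence, outside the core, the equation for $\dot s_j$ involves only the earlier $\dot s_l$. These equations are solved one after another by $\hat R$. It remains to solve, for the core part $\dot s^c$,
\begin{equation}\label{red}
(\LL-\bar B^cD)\dot s^c-DC\hat y[\dot s^c]-D\dot B\bar s=g.
\end{equation}
Here $\hat y[\dot s^c]$ is computed with $g^b=g^y=0$, and only the core rows of $C$ and $\dot B$ appear.

\emph{Step 2. Compactness.} By (C2) we can diagonalize $\bar B^c$, apply the operators $R_\beta$, and take the real part. This gives a uniformly bounded map $G$ such that $(\LL-\bar B^cD)G$ is the identity minus an operator of finite rank, built from the $\delta_\beta$ and $\chi_\beta$. With $\dot s^c=Gf$, Eq.~\eqref{red} becomes
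\[
f-T_\ep f-D\dot B\bar s=g.
\]
We regard $T_\ep$ as acting on functions on $\R$, by restriction to $I$ and extension by zero. Lemma \ref{lim} and (C1) give two facts as $\ep\to0$:

(a) $T_\ep f\to T_0f$ for each $f$;

(b) if $f^\ep$ is bounded, then $T_\ep f^\ep$ has a convergent subsequence.

Indeed, in case (b) the quantities $\dot A_r$, $\dot b_r$ converge locally along a subsequence. Then $D(\dot A_r\bar b_r+\bar A_r\dot b_r)$ converges in $Y$, and so does $D\hat y_r$. In case (a) the same argument applies to the whole sequence. In particular, $T_0$ is compact.

\emph{Step 3. Choice of the list.} The operator $T_0$ depends only on the core and on $\bar h$, and the range of $1-T_0$ is closed with finite codimension. By Lemma \ref{dense}, we can extend the list so that the vectors $D\dot B\bar s$ span a complement of this range. Thus there are bounded linear maps $S_0,\Theta$ with
\[
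(1-T_0)S_0g-D\,\Theta(g)\bar s=g\qquad(\ep=0).
\]
For $\ep>0$ we use the argument of collective compactness \cite{An}. Take $f=g+S_0T_\ep g$, restricted to $I$, and $\dot B=\Theta(T_\ep g)$. On $I$, the residual is $(T_0-T_\ep)S_0T_\ep g+O(\ep\|g\|)$. By (a) and (b), it tends to zero uniformly for $\|g\|\le1$. A Neumann series completes the proof.
\end{proof}
The list is now fixed. Constants $c,c_1$ depend only on it.

\section{From the model to the SKT system. Proof of Proposition \ref{main} (i).}\label{s6}
\head{The species.} We use positive parameters $W,\eta,M,Q,\kappa$, to be chosen in this order and before $\ep$, and a number $\theta\in[0,1]$. Put
\[
w_1:=1+\theta W,\qquad w_2:=1+(1-\theta)W,\qquad w_r:=1\quad(r\ge3).
\]
To the unknowns of \eqref{model} we add two functions $s_0,s_*$ and a number $\lambda_0$. We define
\begin{gather*}
z_r^\pm:=\pm b_r+\eta y_r,\qquad\omega:=\sum_{j=0}^ns_j,\qquad e:=s_*+\omega+\sum_rw_r(z_r^++z_r^-),\\
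\ell_0:=\lambda_0h-\sum_{j=1}^n\ell_j,\qquad c_r:=\eta\lambda_rh+M\omega+\kappa e,\qquad Q_0:=Q-(n+1)M .
\end{gather*}
The densities, and the functions $q$ to be inserted in \eqref{sim}, are
\begin{equation}\label{species}
\begin{aligned}
u_j&=1+\kappa s_j,&q_j&=\kappa(\ell_j+Me)\qquad(0\le j\le n),\\
u_r^\pm&=1+\eta z_r^\pm,\qquad&q_r^\pm&=\eta(\pm A_r+c_r),\\
u_*&=1+\kappa s_*,&q_*&=\kappa Q_0e .
\end{aligned}
\end{equation}
Their number $N$ depends only on the list.

Since $y_r=(z_r^++z_r^-)/2\eta$, each $q$ is a linear form in $s_0,\dots,s_n,z_r^\pm,s_*$. In $e$ all these variables have coefficients at least one. The $A_r$ and $h$ involve only the $s_j$, each of which has coefficient one in $\omega$. So we can fix $M=M(\eta)$ such that \emph{every coefficient of every $q$ is positive}, provided $Q_0>0$ and $B,\alpha,\lambda,\lambda_0$ are within distance one of $\bar B,\bar\alpha,\bar\lambda,0$.

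\head{The equations.} We take $\omega,e$ as unknowns in place of $s_0,s_*$. Taking sums and differences, we see that the equations \eqref{sim} for the species \eqref{species} are equivalent to
\begin{equation}\label{full}
\begin{aligned}
\LL s_j-D\ell_j&=D\big[Me+\kappa s_j(\ell_j+Me)\big]\qquad(1\le j\le n),\\
\LL b_r-DA_r&=D\big[\eta b_rc_r+\eta^2y_rA_r\big],\\
\LL y_r-D(A_rb_r+\lambda_rh)&=D\big[(M\omega+\kappa e)/\eta+\eta y_rc_r\big],\\
\LL\omega-\lambda_0Dh&=D\Big[(n+1)Me+\kappa\sum_{j=0}^ns_j(\ell_j+Me)\Big],
\end{aligned}
\end{equation}
together with
\begin{equation}\label{fast}
\LL_Qe=D(J+\kappa J^\sharp).
\end{equation}
Here $J^\sharp$ is a polynomial in the unknowns whose form is irrelevant, and
\begin{equation}\label{J}
J:=\lambda_0h+2\eta\sum_rw_r\Big[A_rb_r+\lambda_rh+\frac M\eta\omega+\eta y_r(\eta\lambda_rh+M\omega)\Big].
\end{equation}
We first replace \eqref{fast} with
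\begin{equation}\label{relax}
e=R_QD(J+\kappa J^\sharp).
\end{equation}
By Lemma \ref{lin} (i), this implies \eqref{fast} as soon as the number
\[
\delta:=\delta_Q\big(D(J+\kappa J^\sharp)\big)
\]
vanishes.

\head{Application of the control inequality.} Since $QD=\LL-\LL_Q$, Lemma \ref{lin} (ii) gives, for $f\in X_+$,
\begin{equation}\label{gain}
R_QDf=\frac1Q\big(R_Q\LL f-f+f_0(Q)\big),\qquad\|R_QDf\|_X\le\frac cQ\|f\|_{X_+}.
\end{equation}
Write
\[
\omega=Q^{-1/3}\tilde\omega,\qquad\lambda_0=Q^{-1/3}\tilde\lambda_0,\qquad e=Q^{-2/3}\tilde e,
\]
with $\tilde\omega\in X_+$ and $\tilde e\in X$. Multiply the last equation of \eqref{full} by $Q^{1/3}$, and \eqref{relax} by $Q^{2/3}$. The left hand sides then form the map
\[
(U,\tilde\omega,\tilde\lambda_0,\tilde e)\mapsto\big(\GG_\ep(U),\ \LL\tilde\omega-\tilde\lambda_0Dh,\ \tilde e\big).
\]
Our approximate solution is $U_{ap}:=(\bar U,0,0,0)$. By Proposition \ref{right} and Eq.~\eqref{Rhat}, the derivative $L$ of this map at $U_{ap}$ has a right inverse, bounded in terms of the list alone.

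The function $J$ does not contain $e$, so it is a polynomial in elements of the algebra $X_+$, and \eqref{gain} applies to it. Hence, on the unit ball around $U_{ap}$, the right hand sides have $C^1$ norm at most
\[
c\eta^2+C(W,\eta)\,Q^{-1/3}+C(W,\eta,Q)\,\kappa,
\]
uniformly in $\theta$ and in small $\ep$.

Take $\eta$ small, then $Q$ large, then $\kappa\ge0$ and $\ep\ge0$ small. Recalling \eqref{err}, we can apply Proposition \ref{control} with $\EE=c\eta^2$ and $\ell(r)=\EE+cr$, after enlarging $c$. This gives a solution of \eqref{full}, \eqref{relax}, continuous in $\theta$, with
\begin{equation}\label{near}
\|(U,\tilde\omega,\tilde\lambda_0,\tilde e)-U_{ap}\|\le c_1\eta^2 .
\end{equation}

\begin{lemma}\label{sign}
One can fix $W$ so that the following holds for small $\eta$ and all large $Q$. Every solution of \eqref{full}, \eqref{relax}, \eqref{near} with $\ep=\kappa=0$ has $\delta<0$ if $\theta=0$, and $\delta>0$ if $\theta=1$.
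\end{lemma}
\begin{proof} See Appendix \ref{apB}. \end{proof}

\head{Conclusion of the proof.} \emph{Step 1. Vanishing of $\delta$.} Fix $W,\eta,Q$ as above. The signs in Lemma \ref{sign} persist for small $\ep$ and $\kappa$. Otherwise one of them would fail along a sequence $(\ep,\kappa)\to0$. The solutions are bounded in $X_+$; this includes $e$, since $Q$ is fixed. By Lemma \ref{lim} (i), a subsequence converges locally, and we may assume that the numerical unknowns and $\delta$ converge too.

The limit fulfills \eqref{full} and \eqref{near} with $\ep=\kappa=0$, as well as $\LL_Qe=DJ-\delta\chi_Q$ and $e_0(Q)=0$. By Lemma \ref{lin}, it fulfills \eqref{relax} and $\delta=\delta_Q(DJ)$. This contradicts Lemma \ref{sign}.

Now fix a small $\kappa>0$. For each small $\ep$, the intermediate value theorem gives a $\theta$ with $\delta=0$. So the densities \eqref{species} solve \eqref{sim}.

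\emph{Step 2. The coefficients.} Relabel the species from $1$ to $N$. Then $q_i=\sum_jq_{ij}(u_j-1)$, where the $q_{ij}$ are positive and bounded independently of $\ep$. We put
\[
a_{ij}:=\ep q_{ij},\qquad a_{i0}:=1-\ep\sum_jq_{ij}.
\]
For $\ep=\sqrt{2/d}$ small, these numbers are as claimed, and
\begin{equation}\label{ell}
F'(u)\xi\cdot\xi\ge|\xi|^2/2\qquad(u\in[0,2]^N,\ \xi\in\R^N).
\end{equation}
Let $\Phi(x,t):=u(\zeta,\tau)$. Periodicity in $\tau$ is the required scaling law. Since $\eta$ and $\kappa$ are small, $|\Phi_i-1|\le1/4$. By \eqref{near}, $\Phi$ is not constant.

\emph{Step 3. Smoothness.} The function $\Phi$ is bounded, and its first two space derivatives are locally square integrable for $t<0$. So it is a weak solution of $\partial_t\Phi=\operatorname{div}(F'(\Phi)\nabla\Phi)$, also across $x=0$.

We claim that it is H\"older continuous near each point $(x,t)\ne(0,0)$ with $t\le0$. For $t<0$ this follows from $u\in X$. Near $t=0$, $x\ne0$, the variable $\zeta$ is large, and we use the smooth coordinates $|x|$-angle, $t$ and $\xi:=|t|\zeta=(|x|^2/2d+t)/\ep$; the angle plays no role. By \eqref{id},
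\[
|\partial_\tau u+\zeta u'|\le\varphi(\zeta)\quad\text{for some }\varphi\in L^2,
\]
and $\partial_\tau u$ is bounded. Moreover, $\int_{\zeta_1}^{\zeta_2}\varphi\,d\zeta/\zeta\le C|\zeta_1^{-1}-\zeta_2^{-1}|^{1/2}$. Integrating at fixed $\xi$, and then at fixed $t$, we get H\"older continuity of exponent $1/2$ in $t$ and in $\xi$.

By \eqref{ell} and the Schauder estimates, $\Phi$ is smooth up to $t=0$ away from $(0,0)$. \qed

\section{Bounded domains. Proof of Proposition \ref{main} (ii).}\label{s7}
We place the singular point at $(0,0)$, and work on $\overline\Omega\times[-T,0]$. Put $\mathbf1:=(1,\dots,1)$ and $R:=(|x|^2+|t|)^{1/2}$. By (i) and scaling,
\begin{equation}\label{sym}
|\nabla\Phi|\le C/R,\qquad|\partial_t\Phi|\le C/R^2 .
\end{equation}
We look for $u=\mathbf1+\Delta\Psi$, with
\begin{equation}\label{pot}
\partial_t\Psi=F(\mathbf1+\Delta\Psi)-F(\mathbf1),\qquad\partial_\nu\Psi=0 .
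\end{equation}
A smooth solution of \eqref{pot} with $u\in[0,2]^N$ gives \eqref{skt} and $\partial_\nu F(u)=0$. The latter implies $\partial_\nu u=0$, by \eqref{ell}.

\head{The approximate solution.} Let $Z$ be the radial solution of $\Delta Z=\Phi-\mathbf1$ with
\[
Z(0,t)=-\int_t^0\big(F(\Phi(0,t'))-F(\mathbf1)\big)dt'.
\]
Radial harmonic functions are constant, so $\partial_tZ=F(\Phi)-F(\mathbf1)$. Hence $Z$ is smooth up to $t=0$ for $x\ne0$. At $t=0$ it obeys $|Z_i|\le|x|^2/8d$ and $|\nabla Z_i|\le|x|/4d$.

Choose $\chi\in C_c^\infty(\Omega,[0,1])$, equal to one near $0$, with $|x||\nabla\chi|\le1$ and $|x|^2|\Delta\chi|\le1$. A slowly varying function of $\log|x|$ will do. Define
\begin{gather*}
E:=F(\mathbf1+\Delta(\chi Z))-F(\mathbf1)-\chi\partial_tZ,\\
\Psi_{ap}:=\chi Z+tE(x,0),\qquad u_{ap}:=\mathbf1+\Delta\Psi_{ap}.
\end{gather*}
Then $u_{ap}=\Phi$ near $x=0$, and $u_{ap}\in[1/2,3/2]^N$ for small $T$. The error of $\Psi_{ap}$ in \eqref{pot} is smooth up to $t=0$. It vanishes near $x=0$, and also at $t=0$.

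\head{The exact solution.} For $\mu\in(0,1)$, let $\mathcal Y$ be the space of $f\in C^{\mu,\mu/2}(\overline\Omega\times[-T,0])$ with $f(0,0)=0$. Let $\mathcal X$ be the space of $\psi\in C^{2+\mu,1+\mu/2}$ such that $\partial_\nu\psi=0$, and $\psi,\nabla\psi,\nabla^2\psi,\partial_t\psi$ vanish at $(0,0)$. By \eqref{sym}, multiplication by $\mathsf A:=F'(u_{ap})$ is bounded on $\mathcal Y$, uniformly in $T$.

\begin{lemma}\label{loc}
For some $\mu\in(0,1)$, the operator $L:=\partial_t-\mathsf A\Delta:\mathcal X\to\mathcal Y$ has a right inverse bounded uniformly for small $T$.
\end{lemma}
\begin{proof} See Appendix \ref{apC}. \end{proof}

Put $\Psi=\Psi_{ap}+\psi$. Since $F$ is quadratic, \eqref{pot} states that $L\psi$ equals the error of $\Psi_{ap}$, up to sign, plus a quadratic form in $\Delta\psi$. The error is $O(T^{1/2})$ in $\mathcal Y$. So, for small $T$, Proposition \ref{control} gives a solution with $\|\psi\|_{\mathcal X}=O(T^{1/2})$.

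Then $u=u_{ap}+\Delta\psi$ takes values in $[1/4,7/4]^N$. By the Schauder estimates it is smooth on $\overline\Omega\times(-T,0)$. We restrict it to $[-T/2,0)$ and translate time. Since $\Delta\psi=O(R^\mu)$, Eq.~\eqref{asy} holds.

Finally, $\Phi$ cannot be constant in space at all times, since it would then be constant. So $\Phi(x_1,t_1)\ne\Phi(x_2,t_1)$ for some $x_1,x_2,t_1$. By scaling and \eqref{asy}, the difference between the values of $u$ at the two points $(e^{-k\pi}x_l,e^{-2k\pi}t_1)$, $l=1,2$, has a nonzero limit as $k\to\infty$. This gives the remaining statements. \qed

\appendix
\section{Appendix. Proof of Lemmas \ref{alg}, \ref{lin} and \ref{lim}.}\label{apA}
The integral of $1/\rho$ diverges at both ends of $I$. So there are cutoffs $\phi\in C_c^\infty(I)$ increasing to one, monotone on each side of any given point, with $\sup|\rho\phi'|\to0$.

\head{Proof of Lemma \ref{alg}.} For a real function $f$ of $\zeta$, let $G:=\|\phi^2\rho f'^2\|_2$. Integration by parts gives
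\[
G^2=-\int f\,(\phi^4\rho^2f'^3)'\le C\|f\|_\infty\,G\,\big(\|\rho f''\|_2+\|f'\|_2\big).
\]
Hence $\|\rho f'g'\|_2\le C\|f\|_H\|g\|_H$, also for complex functions. The Leibniz rule and \eqref{id} conclude the proof. \qed

\head{Proof of Lemma \ref{lin}.} Put $c:=1+\ep\beta$ and $\xi:=\zeta-\re\beta$. In the $k$-th harmonic, the equation is $ikf+(\zeta-\beta)f'-c\rho f''=g$. For $v=f'$ it gives
\begin{equation}\label{v}
(1+ik)v+(\zeta-\beta)v'-c(\rho v')'=g'.
\end{equation}

\emph{Step 1. Eq.~\eqref{v} has a unique solution with $v,\rho v'\in L^2$.} Multiply by $\phi^2\rho\bar v$, integrate, and take the real part. We have $(\xi\rho)'=2\rho-\re c$, so the terms in $\rho|v|^2$ cancel. The transport term containing $\phi'$ has a favorable sign, since $\xi\phi'\le0$. The other terms containing $\phi'$ tend to zero. Thus
\[
\re c\,\Big(\tfrac12\|v\|_2^2+\|\rho v'\|_2^2\Big)\le\big(|\im\beta|+\ep|c|\big)\|v\|_2\|\rho v'\|_2+\|g\|_2\big(\|\rho v'\|_2+\ep\|v\|_2\big).
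\]
Here $\re c\ge0.9$ and $|\im\beta|+\ep|c|\le1.11<0.9\sqrt2$. Therefore
\[
\|v\|_2+\|\rho v'\|_2\le C\|g\|_2,
\]
which gives uniqueness. The same estimate holds for the Dirichlet problem on compact subintervals of $I$, so that problem is solvable by the Fredholm alternative. A weak limit gives existence.

\emph{Step 2. Definition of $R_\beta$.} If $k\ne0$, put $f:=(g-(\zeta-\beta)v+c\rho v')/ik$. Then $f'=v$, by \eqref{v}.

If $k=0$, Eq.~\eqref{v} says that $g-(\zeta-\beta)v+c\rho v'$ is a constant, which we call $\delta_\beta(g)$. Looking at $|\xi|\le1$, we get $|\delta_\beta(g)|\le C\|g\|_2$. Let
\[
v_*:=\frac\xi{1+\xi^2},\qquad\chi_\beta:=1-(\zeta-\beta)v_*+c\rho v_*'\in L^2 .
\]
We take for $f$ the primitive of $v+\delta_\beta(g)v_*$ vanishing at $\xi=0$.

In both cases $\|ikf+\xi f'\|_2\le C\|g\|_2$. This bounds $f$ on $|\xi|\le1$. It also bounds $(|\xi|^{ik}f)'$ in $L^1(|\xi|>1)$. Hence $\|f\|_H\le C\|g\|_2$, uniformly in $k$.

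Items (i) and (ii) now follow from the construction and from uniqueness. For (iii), integrate the definition of $\delta_\beta$ against $\gamma(\zeta-\beta)$.

\emph{Step 3. Proof of (iv).} In this case Mehler's formula gives
\[
v(\zeta)=\int_0^\infty e^{-(1+ik)t}\int_\R f_k''\big(e^{-t}\zeta+\sqrt{1-e^{-2t}}\,x\big)\gamma(x)\,dx\,dt .
\]
So $|\partial_\zeta^jv|\le C\int_0^\infty e^{-(1+j)t}(1+e^{-t}|\zeta|)^{-j-2}dt\le C(1+|\zeta|)^{-j-1}$. \qed

\head{Proof of Lemma \ref{lim}.} Put $N_k:=\|f_k\|_H+\|(\LL f)_k\|_2$. For $L\ge1$, Eq.~\eqref{id} implies
\begin{equation}\label{tails}
\|f_k'\|_{L^2(|\zeta|>L)}\le C(1+|k|)L^{-1/2}N_k,\qquad|k|\,\|f_k\|_{L^2(|\zeta|<L)}\le CLN_k .
\end{equation}
Item (i) follows from Rellich's theorem, Fatou's lemma and the weight $1+|k|$.

In (ii), the uniform bounds reduce the claim to one harmonic. Any local limit solves the problem with $\ep=0$, so it is identified by Lemma \ref{lin} (i), (ii). The derivatives converge in $L^2$ by Rellich's theorem and the first bound in \eqref{tails}. The term $\ep\rho f''$ is $O(\ep)$. The convergence of $\chi_\beta$ is clear from its formula.

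In (iii), $D(Vf)=V'f+Vf'+O(\ep)$ in $Y$, and we may assume that $V$ has one harmonic. The region $|\zeta|>L$ contributes $O(1/L)N_k$. On $|\zeta|<L$, each fixed harmonic converges by Rellich's theorem. By the second bound in \eqref{tails} and interpolation with $f_k''$, the high harmonics contribute $o(1)N_k$ there as $|k|\to\infty$, uniformly in small $\ep$. \qed

\section{Appendix. Proof of Lemma \ref{sign}.}\label{apB}
Here $\ep=\kappa=0$, and $\delta=\langle J'\rangle_Q$. Constants in $O(\cdot)$ may depend on $W$ and $\eta$, but not on $Q$ or on the solution. Put
\[
\psi:=\big(1+(\zeta-Q)^2/100\big)^{-1},\qquad[f]:=\sum_k\|\psi f_k\|_2 .
\]
Then $|\langle gf\rangle_Q|\le C\|g\|_X[f]$ and $|\langle g'f'\rangle_Q|\le C[g'][f']$.

Let $\mathcal B$ be the class of polynomials in $s_j,b_r,y_r,\omega$, of bounded degree and with coefficients $O(1)$. They are $O(1)$ in $X_+$, and $J\in\mathcal B$. By \eqref{full}, each linear element $f$ of $\mathcal B$ fulfills
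\begin{equation}\label{star}
\LL f=(f^*+a_fe)',\qquad f^*\in\mathcal B,\quad a_f=O(1),
\end{equation}
where $f^*$ and the constant $a_f$ are read off from \eqref{full}.

\emph{Step 1. For $f\in\mathcal B$, both $[f']$ and $[\LL f]$ are $O(Q^{-1})$.} The first bound follows from \eqref{id}, since $Q\psi\le C(1+|\zeta|)\psi^{1/2}$ and $\psi^{1/2}\in L^2$. By \eqref{gain}, $\|e\|_X=O(Q^{-1})$. So \eqref{star} gives the second bound for linear $f$, and \eqref{id} extends it to products.

\emph{Step 2. $[e']=O(Q^{-2})$.} Multiply \eqref{v}, with $\beta=Q$, by $\psi^2\bar v$. Since $(\zeta-Q)\psi'\le0$ and $|\psi'|\le\psi/10$, we get $\|\psi v\|_2\le C\|\psi g\|_2$. Also $|\delta_Q(g)|\le C[g]$. Thus $[(R_Qg)']\le C[g]$. Now use the identity in \eqref{gain} with $f=J$, and Step 1.

\emph{Step 3. Gaussian means of derivatives.} Integration by parts gives
\begin{equation}\label{ibp}
Q\langle gf'\rangle_Q=\langle g\LL f\rangle_Q-\langle g\,\partial_\tau f\rangle_Q-\langle g'f'\rangle_Q .
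\end{equation}
So, for $f,g\in\mathcal B$,
\begin{equation}\label{one}
\langle gf'\rangle_Q=-Q^{-1}\langle g\,\partial_\tau f\rangle_Q+O(Q^{-2}).
\end{equation}
In particular, $\langle f'\rangle_Q=O(Q^{-2})$.

Now let $f,g$ be linear. Eq.~\eqref{ibp} gives $Q\langle f'\rangle_Q=\langle\LL f\rangle_Q$, and the same identity for $fg$ in place of $f$. Insert \eqref{id} and \eqref{star}, and use Step 2 and \eqref{one}. This yields
\begin{equation}\label{two}
\begin{aligned}
\langle f'\rangle_Q&=O(Q^{-3}),\\
Q^2\langle(fg)'\rangle_Q&=-\langle g\,\partial_\tau f^*+f\,\partial_\tau g^*\rangle_Q+O(Q^{-1}).
\end{aligned}
\end{equation}

\emph{Step 4. Conclusion.} We apply \eqref{two} to the terms of \eqref{J}. The bilinear form $\langle g\,\partial_\tau f\rangle_Q$ is bounded on $X$ by an absolute constant.

The linear terms of $J$ contribute $O(Q^{-1})$ to $Q^2\delta$. The products $y_r\omega$ contribute $O(Q^{-1/3})$, since $\omega$ and $\omega^*=\lambda_0h$ have this size. The products $y_rh$ contribute at most $cW\eta^3$ for large $Q$, if $W\ge1$.

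By \eqref{near}, for large $Q$ the functions $A_r,b_r,A_r^*,b_r^*$ are within $c\eta^2$ in $X$ of $\bar A_r,\bar b_r,\bar A_r^*,\bar A_r$, where $\bar A_r^*:=\sum_j\bar\alpha_{rj}\bar\ell_j$. Since $\langle\bar A_r\partial_\tau\bar A_r\rangle_Q=0$, we obtain
\[
\Big|\frac{Q^2\delta}{2\eta}+\sum_rw_r\langle\bar b_r\,\partial_\tau\bar A_r^*\rangle_Q\Big|\le cW\eta^2+O(Q^{-1/3}).
\]
Each mean in the sum is bounded by $c$. It remains to compute the first two.

For $r=1,2$, Eq.~\eqref{extra} gives
\[
\bar b_r=\re\big(m_{1,0}+(-1)^rm_{1,2}\big),\qquad\bar A_r^*=\re\Lambda^2\big(m_{1,0}+(-1)^rm_{1,2}\big).
\]
By \eqref{Lam}, the coefficient of $m_{1,0}$ is $0$ in $\Lambda^2m_{1,0}$, and is $g_1(2)g_1(1)=i-1$ in $\Lambda^2m_{1,2}$. Moreover, $|m_{1,0}|\to1$ as $\zeta\to+\infty$. Hence $\langle\bar b_r\partial_\tau\bar A_r^*\rangle_Q\to(-1)^r/2$. For large $Q$, we conclude that
\[
\Big|\frac{Q^2\delta}{2\eta}-\Big(\theta-\frac12\Big)W\Big|\le c+cW\eta^2 ,
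\]
with a larger $c$. Choose $W\ge1$ with $W>4c$, and then $\eta$ with $c\eta^2<1/4$. \qed

\section{Appendix. Proof of Lemma \ref{loc}.}\label{apC}
The argument follows the Lyapunov--Perron method: finitely many growing modes are removed by the choice of the datum.

\emph{Step 1. An energy estimate on $\R^d$.} Consider
\begin{equation}\label{whole}
\partial_t\psi-F'(\Phi)\Delta\psi=f\qquad\text{on }\R^d\times(-\infty,0).
\end{equation}
For $r>0$, put
\[
\varpi_r:=\exp\big(-\sqrt{1+|x|^2/r^2}\big),\qquad\|\psi\|_r^2:=\int\varpi_r\big(|\psi|^2+r^2|\nabla\psi|^2\big)dx .
\]
Test \eqref{whole} with $\varpi_r\psi-r^2\operatorname{div}(\varpi_r\nabla\psi)$. Using \eqref{ell} and $|\nabla\varpi_r|\le\varpi_r/r$, we obtain
\begin{equation}\label{en}
\frac d{dt}\|\psi\|_r^2\le Cr^{-2}\|\psi\|_r^2+Cr^2\int\varpi_r|f|^2dx .
\end{equation}
No derivative of $\Phi$ enters here, so $C$ is uniform up to $t=0$.

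\emph{Step 2. The period map.} Let $\lambda:=e^{-\pi}$, and let $\mathcal H$ be the Hilbert space with norm $\|\cdot\|_1$. Define $\mathcal M:\mathcal H\to\mathcal H$ by solving \eqref{whole} with $f=0$ from $t=-1$ to $t=-\lambda^2$, and then replacing $x$ with $\lambda x$. This operator is compact, because the evolution is locally smoothing and $\varpi_\lambda/\varpi_1\to0$ at infinity. So we can choose $\mu\in(0,1)$ such that no point of its spectrum has modulus $\lambda^{2+\mu}$.

Let $f(0,0)=0$, and let $f$ have parabolic H\"older seminorm of order $\mu$ at most one. Then $|f|\le CR^\mu$. For $k\in\mathbf Z$, put $\psi_k:=\lambda^{-k(2+\mu)}\psi(\lambda^k\,\cdot,-\lambda^{2k})$. By the scaling law of $\Phi$, Eq.~\eqref{whole} amounts to
\[
\psi_{k+1}=\lambda^{-2-\mu}\mathcal M\psi_k+f_k,
\]
where $f_k$ is linear in $f$ and $\|f_k\|_1\le C$, by \eqref{en}. Sum the stable spectral part forward in $k$, and the finite dimensional unstable part backward. This gives a bounded solution $(\psi_k)$, linear in $f$.

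For $r=\lambda^k$, Eq.~\eqref{en} now gives $\|\psi(t)\|_r\le Cr^{2+\mu+d/2}$ on the whole interval $-r^2\le t<0$. Given $(x,t)$, take such an $r$ in $[2R,2R/\lambda]$. Apply the interior Schauder estimate on the backward cylinder of radius $R/2$ at $(x,t)$, where \eqref{sym} controls the coefficients. We get
\[
|\psi|+R|\nabla\psi|+R^2\big(|\nabla^2\psi|+|\partial_t\psi|\big)\le CR^{2+\mu},
\]
and a bound $C$ for the seminorms of order $2+\mu$ on the cylinder of radius $R/4$. Together these bound $\psi$ in $C^{2+\mu,1+\mu/2}$ on bounded sets, up to $t=0$. They also show that $\psi,\nabla\psi,\nabla^2\psi,\partial_t\psi$ vanish at $(0,0)$.

\emph{Step 3. Passing to $\Omega$.} Let $\chi_1$ be a cutoff equal to one for $|x|\le r_1$, and supported where $u_{ap}=\Phi$. Given $f\in\mathcal Y$, extend $\chi_1f$ by zero in space, and as a constant in time for $t<-T$. Let $\psi^{(1)}$ be the solution from Step 2 with this source. Then $g:=f-L(\chi_1\psi^{(1)})$ vanishes for $|x|\le r_1$, and $\|g\|_{\mathcal Y}\le C\|f\|_{\mathcal Y}$.

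Let $\tilde{\mathsf A}$ be a smooth matrix obeying the bound in \eqref{ell}, and equal to $\mathsf A$ for $|x|\ge r_1/2$. Solve
\[
\partial_t\psi^{(2)}-\tilde{\mathsf A}\Delta\psi^{(2)}=g,\qquad\partial_\nu\psi^{(2)}=0,\qquad\psi^{(2)}(-T)=0 .
\]
Its $C^{2+\mu,1+\mu/2}$ norm is at most $C\|f\|_{\mathcal Y}$, uniformly in $T$. Since the datum is zero, the $C^{\mu,\mu/2}$ norms of $\psi^{(2)}$ and $\nabla\psi^{(2)}$ are $o(1)\|f\|_{\mathcal Y}$ as $T\to0$.

Finally, take a cutoff $\chi_2$ vanishing for $|x|\le r_1/2$ and equal to one for $|x|\ge r_1$. Then $\chi_1\psi^{(1)}+\chi_2\psi^{(2)}\in\mathcal X$, and
\[
L\big(\chi_1\psi^{(1)}+\chi_2\psi^{(2)}\big)=f-\mathsf A\big(2\nabla\chi_2\cdot\nabla\psi^{(2)}+\psi^{(2)}\Delta\chi_2\big).
\]
The last term is $o(1)\|f\|_{\mathcal Y}$, and a Neumann series removes it. \qed

\end{document}
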